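\documentclass[a4paper,10pt]{article}
\usepackage{fullpage}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\ee}{\mathcal{E}}
\newcommand{\mx}{\mathfrak{m}}
\newcommand{\nx}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Li}{Li}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Non-massive Frobenius manifolds as limits of massive ones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
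Let $A$ be a commutative Frobenius algebra. We show that every Frobenius manifold with tangent algebra $A$ at some point is a limit of massive ones if and only if each local factor of $A$ is the Jacobian algebra of a singularity of type $A_\mu$ or $D_\mu$, or has Hilbert function $(1,3,1)$. No Euler field is required. In particular, the semisimple solutions of the WDVV equations are dense among all solutions exactly in dimension $n\le 5$. For $n\geq 6$ we prove that the general solution depends on functions of exactly $\lfloor n/2\rfloor-1$ variables. We also construct a projective threefold with $b_2=3$ whose even quantum cohomology is not a limit of massive Frobenius manifolds, although all its tangent algebras are smoothable.
\end{abstract}

\section{Introduction}

B.~Dubrovin introduced Frobenius manifolds as the geometric form of the solutions of the WDVV equations (\cite{Dub92,Dub96}). Most of the theory concerns the \emph{massive} ones, whose multiplication is semisimple at a general point. The manifolds obtained by unfolding isolated critical points are all of this kind, both in the local construction of K.~Saito and M.~Saito (\cite{KSai83,MSai89}) and in the global one of A.~Douai and C.~Sabbah (\cite{DouSab03}). Quantum cohomology, on the other hand, is rarely massive.

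I.~de~Gregorio showed in \cite{deGre} that singularity theory also reaches some non-massive manifolds, by a passage to the limit. When a plane curve acquires a quasi-homogeneous singularity, the massive manifolds attached to a function on it converge to a manifold which is nowhere semisimple. The large radius limit of a semisimple quantum cohomology is another instance, and C.~Teleman counts such degenerations among the open problems of the subject (\cite{Tel10}).

It is natural to ask which Frobenius manifolds can be reached in this way. The tangent algebras of a limit must be smoothable. This condition is empty for complete intersections, and for all Frobenius algebras of dimension at most $13$ (\cite{CJN15}). In the other direction, the reconstruction theorem of C.~Hertling and Yu.~Manin (\cite{HerMan04}) shows readily that a manifold is a limit if its tangent algebra has a single generator; see \cite{DavHer17} for the case where the generator is the Euler field. We know of no earlier result beyond these.

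In this article we determine the algebras $A$ for which \emph{every} Frobenius manifold with tangent algebra $A$ is a limit of massive ones. They are the products of the Jacobian algebras of the singularities $A_\mu$ and $D_\mu$ and of one further algebra of dimension five (Theorem~\ref{thm:main}). Hence all Frobenius manifolds of dimension $n$ are limits if and only if $n\leq5$. The main step is Theorem~\ref{thm:generic}: a manifold of any dimension is a limit if the local factors of its general tangent algebra are stretched in the sense of J.~Sally (\cite{Sal79}). This covers the even quantum cohomology of complete intersections of Calabi--Yau or general type.

We also measure how far the massive manifolds are from being dense. They depend on functions of one variable (\cite{Dub92}). We attach an integer $\iota(A)$ to $A$ and prove that, when $\iota(A)\geq2$, the manifolds with tangent algebra $A$ depend on functions of exactly $\iota(A)$ variables. For the full WDVV system in dimension $n\geq6$ the number of variables is $\lfloor n/2\rfloor-1$ (Theorem~\ref{thm:growth}). In the last section we show that the failure of density occurs in geometry, for threefolds with $b_2=3$.

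Limits are understood in the sense of convergence of all Taylor coefficients of the potential. The approximating manifolds have a flat identity, but are not asked to have an Euler field. One cannot ask for it already in dimension four (Remark~\ref{rem:euler}). The negative results hold a fortiori for stronger notions of limit.

The starting point is a familiar observation (cf.~\cite{KonMan94}): the WDVV equations impose no condition on the Yukawa coupling of a Calabi--Yau threefold. With two K\"ahler parameters this gives more solutions than the massive ones can approximate, much as in A.~Iarrobino's construction of non-smoothable algebras (\cite{Iar72}). Theorem~\ref{thm:main} says that whenever an algebra carries a manifold which is not a limit, it carries one of this elementary kind.

\section{Preliminaries}
\label{sec:prelim}

Put $V=\cc^n$. A \emph{Frobenius germ} is a triple $(\eta,e,F)$, where $\eta$ is a non-degenerate symmetric bilinear form on $V$, $e\in V$, and $F$ is a convergent power series on $V$ without terms of degree $\leq2$. We require that the product defined by
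\[
\eta(a\circ_t b,c)=\partial_a\partial_b\partial_cF(t)
\]
be associative with identity $e$. A Frobenius manifold is a connected complex manifold with a flat metric and a multiplication which are locally of this form. The algebra $(V,\circ_0)$ is the \emph{tangent algebra} of the germ. Formal germs over a $\cc$-algebra are defined in the same way.

We regard the Hessian $F''(t)$ as an $\eta$-symmetric endomorphism of $V$, so that $F''(t)e=t$. For $r\geq3$, the \emph{$r$-jet} of a germ consists of $\eta$, $e$ and the terms of $F$ of degree $\leq r$. It is a point of a variety $J^r$, open in an affine space.

\begin{definition}
Let $L^r\subset J^r$ be the closure, in the classical topology, of the set of $r$-jets of massive germs. A germ is a \emph{limit} if its $r$-jet lies in $L^r$ for all $r$. Equivalently, there is a sequence of massive germs whose metrics, identities and Taylor coefficients converge to its own.
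\end{definition}

The next lemma is the unfolding theorem of \cite{HerMan04} without Euler field. We repeat their argument because we need it with parameters. A vector is \emph{cyclic} for a family of endomorphisms if it generates the whole module under them.

\begin{lemma}
\label{lem:unfold}
Let $R$ be a local $\cc$-algebra and $\eta$ a non-degenerate symmetric form on $R^n$. Let $B$ be an $\eta$-symmetric matrix over $R[[s_1,\dots,s_m]]$ with $B(0)=0$, whose partial derivatives $B_i$ commute. Let $e$ be cyclic for the $B_i(0)$. Then there is a unique formal Frobenius germ $(\eta,e,F)$ over $R$ with
\[
F''(B(s)e)=B(s).
\]
Its $r$-jet depends only on $\eta$, $e$ and the terms of $B$ of degree $\leq r-2$. If $R=\cc$ and $B$ converges, so does $F$.
\end{lemma}
\begin{proof}
By Nakayama's lemma, evaluation at $e$ identifies the algebra generated by the $B_i$ with $R[[s]]^n$. Any matrix commuting with the $B_i$ lies in this algebra.

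Given $a\in R^n$, we claim that $B$ extends uniquely to one more variable $u$ so that all partial derivatives commute and $(\partial_uB)e=a$. Suppose that $B$ is known modulo $u^{j}$ and that the $B_i$ commute modulo $u^j$. Then $\partial_uB$ must be, modulo $u^j$, the unique polynomial $C$ in the $B_i$ with $Ce=a$. It is symmetric and determines $B$ modulo $u^{j+1}$. The identity
\[
\partial_u[B_i,B_l]=\partial_i[\partial_uB,B_l]-\partial_l[\partial_uB,B_i]
\]
shows that the $B_i$ commute modulo $u^{j+1}$, and the claim follows.

If $G_1,\dots,G_n$ are monomials in the $B_i$ such that the $G_je$ form a basis, the equation just solved is
\begin{equation}
\label{eq:ck}
\partial_uB=\sum g_jG_j,\qquad\text{where}\quad \sum g_jG_je=a .
\end{equation}
This gives the assertion on jets, and convergence by the Cauchy--Kovalevskaya theorem.

Adding $n$ variables in this way, we obtain $B(s,u)$ with $t:=B(s,u)e=B(s)e+u$. In the coordinates $(s,t)$ the $s$-derivatives of $B$ kill $e$, so they vanish and $B$ is a function of $t$. The tensor $\eta(\partial_aB\,b,c)=\eta(\partial_aB\,\partial_bB\,e,c)$ is totally symmetric. Therefore $B=F''$ for a Frobenius germ $F$. Conversely, for any $F$ as in the statement, $F''(B(s)e+u)$ is an extension of the above kind, which proves uniqueness.
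\end{proof}

\begin{proposition}
\label{prop:L}
The set $L^r$ is an irreducible algebraic variety of dimension at most $n+(r-1)\binom{n+1}{2}$. If $K\supset\cc$ is a field and the tangent algebra of a formal germ over $K$ is generated by one element, then the $r$-jet of the germ lies in $L^r(K)$.
\end{proposition}
\begin{proof}
Let $U$ be the variety of triples $(\eta,e,B)$ as in Lemma~\ref{lem:unfold}, with $B$ a polynomial of degree $\leq r-2$ in one variable. It is irreducible, of the stated dimension. By \eqref{eq:ck}, taking the $r$-jet of $F$ is a morphism $U\to J^r$.

A germ whose tangent algebra is generated by $y$ is recovered from $B(s)=F''(sy)$, so its jet is the image of a $K$-point of $U$. This applies to a massive manifold at a general point. Conversely, the dense open subset of $U$ where $B'(0)$ has distinct eigenvalues gives massive germs. Thus $L^r$ is the closure of the image of $U$. This image is constructible, so its classical and Zariski closures agree.
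\end{proof}

\begin{corollary}
\label{cor:point}
If one germ of a Frobenius manifold is a limit, then all its germs are.
\end{corollary}
\begin{proof}
Let $G$ be a regular function vanishing on $L^r$. Its iterated total derivatives vanish on the jets of massive germs, hence on those of limits. So $G$, evaluated on the $r$-jet at a variable point, is a holomorphic function with a zero of infinite order. It vanishes identically, and we conclude by connectedness.
\end{proof}

We shall deform Frobenius germs through their structure connections. Let $\oo=R[[s_1,\dots,s_m]]$. Adapting the terminology of \cite{HerMan04}, we call \emph{$(TP)$-structure} a free $\oo[[z]]$-module $\ee$ of finite rank together with:
\begin{enumerate}
\item[(i)] a flat connection $\nabla$ on $\ee[z^{-1}]$ in the variables $s_i$, such that the operators $D_i=z\nabla_i$ preserve $\ee$;
\item[(ii)] a flat perfect pairing $P:\ee\times\ee\to\oo[[z]]$, linear in the first argument, with $P(b,a)(z)=P(a,b)(-z)$.
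\end{enumerate}
The \emph{value} of a section is its class in $E=\ee/(s,z)\ee$. On $E$ the pairing induces a symmetric form $\eta$, and the $D_i$ induce commuting symmetric endomorphisms $C_i$. These generate the \emph{Higgs algebra} of $\ee$. A Frobenius germ $M$ has the $(TP)$-structure $\ee(M)=\Theta_M[[z]]$, with $D_a=z\partial_a+a\circ{}$ and $P(a,b)=\eta(a(z),b(-z))$.

A \emph{marking} of $\ee$ is an isometry $\ee|_{s=0}\cong R^n[[z]]$, for a constant form $\eta$, together with a vector $e$ which is cyclic for the $C_i$. The following construction is standard (cf.~\cite{Sab98,Bar01}).

\begin{lemma}
\label{lem:frame}
A marking extends uniquely to a trivialisation of $\ee$ in which $P=\eta$ and $D_i=z\partial_i+\partial_iB$, with $B=B(s)$ symmetric and $B(0)=0$.
\end{lemma}
\begin{proof}
Take any trivialisation extending the marking. Let $\Psi\in GL_n(R((z))[[s]])$ be the matrix of horizontal sections with $\Psi(0)=1$. By induction on the order in $s$ there is a unique factorisation $\Psi=\Psi_+\Psi_-$, where $\Psi_+$ involves only non-negative powers of $z$ and $\Psi_--1$ only negative powers.

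In the basis given by $\Psi_+$, the matrix of $D_i$ is $-z(\partial_i\Psi_-)\Psi_-^{-1}$. It is regular and has no positive powers of $z$, so it equals $\partial_iB$, where $-B$ is the coefficient of $z^{-1}$ in $\Psi_-$. The matrix of $P$ is regular and, by flatness, differs from $\eta$ by negative powers of $z$. So it is $\eta$, and then $B$ is symmetric. Uniqueness follows from that of the factorisation.
\end{proof}

Lemmas~\ref{lem:frame} and~\ref{lem:unfold} attach a formal Frobenius germ $F(\ee)$ to a marked $(TP)$-structure. For $\ee(M)$ with its natural marking we recover $M$. By uniqueness, the construction commutes with change of $R$, and \emph{$F(\ee)$ does not change if we restrict $\ee$ to a submanifold on which the Higgs algebra is the same}.

Given $(TP)$-structures on several bases, their \emph{external sum} is the orthogonal sum of their pull-backs to the product of the bases.

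\begin{lemma}
\label{lem:split}
Let $M$ be a formal Frobenius germ over $\cc$ whose tangent algebra has local factors $A_1,\dots,A_p$. There are formal germs $M_j$ with tangent algebras $A_j$, and an isomorphism of formal manifolds $M\cong\prod M_j$ respecting the multiplication, under which $\ee(M)$ is isomorphic to the external sum of the $\ee(M_j)$. If $\dim A_j\geq2$, we may take the identity of $M_j$ to be isotropic.
\end{lemma}
\begin{proof}
Choose a flat vector field $a$ with distinct eigenvalues on the $A_j$. By Hensel's lemma $\ee(M)$ splits accordingly modulo $z$. The commutator with $a\circ{}$ is invertible on off-diagonal blocks, so successive gauge transformations $1+z^lQ_l$ make $D_a$ block diagonal. For the same reason, the lowest coefficient in $z$ of an off-diagonal block of any other $D_b$, or of $P$, must vanish. Hence $\ee(M)=\bigoplus\ee_j$ orthogonally.

Mark each $\ee_j$, using an orthonormal basis at the origin and a unit $e_j$ of $A_j$. If $\dim A_j\geq2$, we can make $e_j$ isotropic by adding an element of the socle. Put $M_j=F(\ee_j)$. Then $\ee_j$ is the pull-back of $\ee(M_j)$ by the map $B_je_j$. The product of these maps has differential $b\mapsto(b\circ e_j)_j$, so it is an isomorphism. It respects the multiplication because this is determined by the operators $D_b$ modulo $z$.
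\end{proof}

\section{Frobenius algebras}
\label{sec:algebras}

Let $(A,\mx)$ be a local Frobenius algebra with metric $\eta$, and let $k=\dim\mx/\mx^2$. Suppose first that $k\geq2$. Let $\sigma$ be the generator of the socle $\mx^\perp$ with $\eta(\sigma,e)=1$, and put
\[
\nx=\Ann(\mx^2)=(\mx^2)^\perp .
\]
We have $\sigma\in\mx^2$, so $\nx\subset\mx$, and $\dim\nx=k+1$. Since $\nx\circ\mx$ is orthogonal to $\mx$,
\begin{equation}
\label{eq:N}
\xi\circ a=\eta(\xi,a)\,\sigma\qquad(\xi\in\nx,\ a\in\mx).
\end{equation}

\begin{definition}
For $k\geq2$ we set
\[
\rho(A)=\dim\frac{\mx}{\mx^2+\nx},\qquad \iota(A)=\Big\lfloor\frac{k+\rho(A)}{2}\Big\rfloor .
\]
For $k\leq1$ we set $\rho(A)=\iota(A)=k$. For an arbitrary Frobenius algebra, $\rho$ and $\iota$ are the maxima over the local factors.
\end{definition}

These numbers do not depend on $\eta$. The local algebras with $\rho\leq1$ are the stretched Gorenstein algebras of \cite{Sal79}, those in which $\mx^2$ is principal; we shall not use this description.

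A \emph{derivation} at a local factor is a linear form which kills the identity of that factor, the square of its maximal ideal, and the other factors. We identify $A^*$ with $A$ by means of $\eta$.

\begin{lemma}
\label{lem:iota}
Let $A$ be a local Frobenius algebra of dimension $n$.
\begin{enumerate}
\item If $k\geq2$, the derivations which vanish on $\nx$ form an isotropic space of dimension $\rho(A)$. The largest dimension of an isotropic space of derivations is $\iota(A)$, and $\iota(A)\leq\lfloor n/2\rfloor-1$.
\item We have $\iota(A)\leq1$ if and only if $A$ is one of the algebras
\begin{equation}
\label{eq:list}
\cc[y]/(y^\mu)\ \ (\mu\geq1),\qquad \cc[x,y]/(xy,\,x^2-y^{\mu-2})\ \ (\mu\geq4),\qquad Q_3,
\end{equation}
where $Q_k=\cc[x_1,\dots,x_k]/(x_ix_j,\ x_i^2-x_j^2:\ i\neq j)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The derivations form the space $\nx\cap e^\perp\cong\nx/\cc\sigma$, of dimension $k$. The radical of $\eta$ on it is $(\nx\cap\mx^2)/\cc\sigma$, of dimension $\rho$. A maximal isotropic subspace therefore has dimension $\rho+\lfloor(k-\rho)/2\rfloor=\iota$. Moreover $n=1+k+\dim\mx^2\geq k+\rho+2$.

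The algebras with $k\leq1$ form the first series in \eqref{eq:list}. If $k\geq2$, then $\iota\leq1$ means that $(k,\rho)$ is $(2,0)$, $(3,0)$ or $(2,1)$. When $\rho=0$ we have $\mx=\nx$, and \eqref{eq:N} gives $A\cong Q_k$. The algebra $Q_2$ is the case $\mu=4$ of the second series. When $(k,\rho)=(2,1)$, choose generators $x\in\nx$ and $y\in\mx$ with $\eta(x,x)=1$ and $\eta(x,y)=0$. Then $xy=0$ and $x^2=\sigma$, while $y^3\neq0$ because $y\notin\nx$. The last non-zero power of $y$ lies in the socle, and we obtain the second series with $\mu\geq5$. Conversely, in that series $x\in\nx\setminus\mx^2$, so $\rho\leq1$.
\end{proof}

The first two series in \eqref{eq:list} are the Jacobian algebras of $A_\mu$ and $D_\mu$.

\subsection{Characteristic directions}

Let $A$ be any Frobenius algebra and $c(a,b,d)=\eta(a\circ b,d)$. Let $\Xi(A)\subset A^*$ be the set of $p$ such that $c+\eps p^3$ defines, modulo $\eps^2$, an associative product with identity $e$. Explicitly, $p(e)=0$ and
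\begin{equation}
\label{eq:cocycle}
p(a\circ b)\,p(a')\,p(b')+p(a)\,p(b)\,p(a'\circ b')\quad\text{is symmetric in }a,b,a',b'.
\end{equation}

\begin{lemma}
\label{lem:xi}
The set $\Xi(A)$ is the union of the lines spanned by differences of two characters and of the spaces of derivations at the local factors.
\end{lemma}
\begin{proof}
Each of these forms satisfies $p(a\circ b)=p(a)\chi(b)+\chi(a)p(b)$ for some linear form $\chi$, which implies \eqref{eq:cocycle}. Conversely, let $0\neq p\in\Xi(A)$. Taking $a,b\in\ker p$ in \eqref{eq:cocycle}, we see that $\ker p$ is a subalgebra. The annihilator in $\ker p$ of the line $A/\ker p$ is an ideal $I$ of $A$ of codimension two. The quotient $A/I$ is $\cc\times\cc$ or $\cc[y]/(y^2)$, and $p$ is a form on it which kills $1$.
\end{proof}

\begin{corollary}
\label{cor:semi}
If a germ has tangent algebra $A$, then $\rho(V,\circ_t)\leq\max(1,\iota(A))$ for all small $t$.
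\end{corollary}
\begin{proof}
Otherwise, by Lemma~\ref{lem:iota}, there are points $t\to0$ for which $\Xi(V,\circ_t)$ contains an isotropic subspace of dimension $\max(1,\iota(A))+1$. The conditions defining $\Xi$ are closed and the Grassmannian is compact, so $\Xi(A)$ contains such a subspace too. Its dimension is at least two, so it consists of derivations at one local factor. This contradicts Lemma~\ref{lem:iota}.
\end{proof}

\begin{proposition}
\label{prop:many}
Suppose that $\iota=\iota(A)\geq2$, and let $p_1,\dots,p_\iota$ be a basis of an isotropic space of derivations at a local factor. For any convergent series $\Phi$ of order $\geq4$,
\begin{equation}
\label{eq:many}
F(t)=\tfrac16c(t,t,t)+\Phi(p_1(t),\dots,p_\iota(t))
\end{equation}
defines a Frobenius germ with tangent algebra $A$. If $\Phi$ is a general polynomial of large degree, this germ is not a limit.
\end{proposition}
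\begin{proof}
Let $W$ be the span of the $p_i$. At each point the third derivative of $F$ is $c+\varphi$ with $\varphi\in\Sym^3W$. The associativity equations are quadratic. Their part linear in $\varphi$ vanishes, because $\varphi$ is a sum of cubes of elements of $\Xi(A)$. Their part quadratic in $\varphi$ vanishes, because $W$ is isotropic. The identity is unchanged, since $p_i(e)=0$.

The $r$-jets of these germs form an affine space of dimension $\binom{r+\iota}{\iota}-\binom{3+\iota}{\iota}$. By Proposition~\ref{prop:L}, this exceeds $\dim L^r$ for large $r$.
\end{proof}

\section{The structure connection}
\label{sec:connection}

We now study the germs whose general tangent algebra has $\rho\leq1$. The aim is to find enough sections which are horizontal along $\nx$. They will allow us to deform the connection in the one remaining direction without destroying its flatness.

Let $K$ be a field and $\ee$ a $(TP)$-structure over $\oo=K[[t,s]]$, where $t$ and $s$ are two groups of variables. A section is \emph{$s$-horizontal} if it is killed by all the $D_{s_i}$. A \emph{null section} is an $s$-horizontal section $v\in\ee$, with non-zero value, such that
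\[
P(v,v)=0\qquad\text{and}\qquad D_{s_i}(v^\perp)\subset\oo v+z\ee\quad\text{for all }i .
\]

\begin{lemma}
\label{lem:kappa}
Let $v$ be a null section with value $\sigma$. Every vector of $E$ orthogonal to $\sigma$ is the value of a section $\kappa\in v^\perp$ such that
\[
D_{s_i}\kappa=(\partial_{s_i}w)\,v\quad\text{for all }i,
\]
where $w\in\oo$ is a function vanishing on $s=0$.
\end{lemma}
\begin{proof}
The direct summand $v^\perp$ contains $v$ and is stable under the $D_{s_i}$. So the free module $v^\perp+z^{-1}\oo[[z]]v$ is stable under the $\nabla_{s_i}$. Any element of $v^\perp|_{s=0}$ therefore extends to an $s$-horizontal element of this module. We write the latter as $\kappa-z^{-1}wv$ with $\kappa\in v^\perp$ and $w\in\oo$.
\end{proof}

In the next lemma and in Proposition~\ref{prop:slice}, $M$ is a formal Frobenius germ over $\cc$ with the following properties:
\begin{equation}
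\label{eq:hyp}
\Theta_M=\oo e\oplus\mx\ \text{ with $\mx$ a nilpotent ideal},\qquad \mx^2\text{ is a subbundle},\qquad \eta(e,e)=0 .
\end{equation}
We assume that $k=\operatorname{rank}\mx/\mx^2\geq2$. Then $\sigma$ is a vector field, $\nx$ is a subbundle of rank $k+1$, and \eqref{eq:N} holds for sections. The character $\eta(\sigma,\cdot)$ of $\Theta_M$ is the differential of $t_1=\Tr F''/\dim M$.

\begin{lemma}
\label{lem:null}
The distribution $\nx$ is integrable. Let $(t_1,t_2,\dots;s_1,\dots,s_{k+1})$ be coordinates in which it is spanned by the $\partial_{s_i}$. Then $\ee(M)$ has a null section with value $\sigma(0)$, and every vector in the fibre of $\mx^2$ at the origin is the value of an $s$-horizontal section of $\ee(M)$.
\end{lemma}
\begin{proof}
Write $\partial$ for the Levi-Civita connection, and $c$ and $T$ for the third and fourth derivatives of $F$. The form $H(a,b)=\eta(\partial_a\sigma,b)$ is the Hessian of $t_1$, so it is symmetric. For $a\in\mx$ and any vector field $d$ we have $\partial_da+H(d,a)e\in\mx$. Differentiating the identity $c(\xi,a,b)=0$, for $\xi\in\nx$ and $a,b\in\mx$, we get
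\begin{equation}
\label{eq:T}
T(d,\xi,a,b)=-c(\partial_d\xi,a,b)+H(d,a)\eta(\xi,b)+H(d,b)\eta(\xi,a).
\end{equation}
For $a=\xi$ this reads
\[
T(d,\xi,\xi,b)=2H(d,\xi)\eta(\xi,b)+H(d,b)\eta(\xi,\xi).
\]
The symmetry of $T$ in $b,d\in\mx$ now gives $\partial_\xi\sigma\wedge\xi=0$ in $\bigwedge^2(\Theta_M/\oo\sigma)$, for every section $\xi$ of $\nx$. Apply this to a basis $\xi_1,\dots,\xi_k,\sigma$ of $\nx$ and to the sums of two of its elements. As $k\geq2$, we obtain a function $h$ and a linear form $\theta$ on $\nx$ with
\begin{equation}
\label{eq:h}
\partial_\xi\sigma=h\xi+\theta(\xi)\sigma\qquad(\xi\in\nx).
\end{equation}
Take $d=\xi'\in\nx$ in \eqref{eq:T}. By \eqref{eq:h} the sum of the last two terms is symmetric in $\xi$ and $\xi'$. Hence $c([\xi,\xi'],a,b)=0$, that is, $[\xi,\xi']\in\nx$.

Since $\partial$ is flat, \eqref{eq:h} implies
\[
\big(\xi h-h\theta(\xi)\big)\xi'-\big(\xi'h-h\theta(\xi')\big)\xi+d\theta(\xi,\xi')\,\sigma=0 .
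\]
Using $k\geq2$ again, we find that $\xi h=h\theta(\xi)$ for $\xi\in\nx$, and that $\theta$ is closed along the leaves. Choose a function $g$ with $g(0)=1$ and $\xi g=\theta(\xi)g$, and put
\[
v=g^{-1}(\sigma-zhe).
\]
This section is $s$-horizontal, because
\[
\nabla_\xi(\sigma-zhe)=h\xi+\theta(\xi)\sigma-z(\xi h)e-h\xi=\theta(\xi)(\sigma-zhe).
\]
Moreover $P(v,v)=-z^2g^{-2}h^2\eta(e,e)=0$, and $v^\perp$ reduces to $\mx$ modulo $z$. By \eqref{eq:N}, $v$ is a null section.

Finally, let $a=\partial_{t_j}$ with $j\geq2$. Then $a\in\mx$, so $D_av\in z\ee(M)$. For $\kappa$ and $w$ as in Lemma~\ref{lem:kappa}, the section
\[
D_a(\kappa-z^{-1}wv)=D_a\kappa-(\partial_aw)v-wz^{-1}D_av
\]
is $s$-horizontal and lies in $\ee(M)$. Its value is the product of $a(0)$ with the value of $\kappa$, and the latter is an arbitrary vector of $\mx$. The fields $a$ span $\mx$ modulo $\nx$. By \eqref{eq:N}, these products and $\sigma$ span $\mx^2$.
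\end{proof}

For $a,b\in E$ we write $a\otimes b$ for the endomorphism $d\mapsto\eta(b,d)a$.

\begin{definition}
A $(TP)$-structure over $K[[t,s_1,\dots,s_q]]$, with $t$ a single variable, is \emph{adapted of index $q$} if $C_t$ is invertible and, when $q\geq1$:
\begin{enumerate}
\item[(a)] there is a null section, with value $\sigma$;
\item[(b)] $C_{s_i}=\sigma\otimes x_i+x_i\otimes\sigma$, where $x_1,\dots,x_q\in E$ are orthonormal and orthogonal to $\sigma$;
\item[(c)] every vector of $Z=\{\sigma,x_1,\dots,x_q\}^\perp$ is the value of an $s$-horizontal section.
\end{enumerate}
\end{definition}

\begin{proposition}
\label{prop:slice}
Suppose that the tangent algebra $A$ of $M$ has $\rho(A)\leq1$. Then $M$ has a submanifold on which $\ee(M)$ is adapted and has Higgs algebra $A$.
\end{proposition}
\begin{proof}
Put $q=k-1$. At the origin, $\eta$ has rank $k-\rho\geq q$ on $\nx$. So we can choose orthonormal vectors $x_1,\dots,x_q\in\nx$. Adding multiples of $\sigma$, we make them orthogonal to $e$. By \eqref{eq:N}, multiplication by $x_i$ is then $\sigma\otimes x_i+x_i\otimes\sigma$. The space $Z$ lies in $\mx$ and contains $\mx^2$ as a hyperplane. If $y\in Z\setminus\mx^2$, then $e+y,x_1,\dots,x_q$ generate $A$.

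Choose the coordinates of Lemma~\ref{lem:null} so that $e+y$ is tangent to $s=0$. Let $\Gamma$ be a curve in $s=0$ with this tangent vector, and let $M'$ be the union of the leaves of $\nx$ through $\Gamma$. These leaves are the level sets of $t=t_1$ in $M'$.

Let $\kappa$ and $w$ be given by Lemma~\ref{lem:kappa} for the vector $y$. At the origin $dw(\xi)=\eta(\xi,y)$ for $\xi\in\nx$. This form is non-zero because $y\notin\mx^2$, and it kills the $x_i$. So $w=0$ is a smooth hypersurface of $M'$ tangent to $e+y,x_1,\dots,x_q$. Inside it choose a submanifold with coordinates $(t,s_1,\dots,s_q)$ having these coordinate vectors at the origin.

On this submanifold the $s$-directions are tangent to $\nx$ and $w$ vanishes. Hence $\kappa$ and the sections of Lemma~\ref{lem:null} are $s$-horizontal. Their values span $\cc y+\mx^2=Z$.
\end{proof}

\subsection{Deformation to massive manifolds}

\begin{proposition}
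\label{prop:deform}
Let $K\supset\cc$ be an algebraically closed field, and let $\ee$ be an external sum of adapted $(TP)$-structures over $K$. For any marking of $\ee$ and any $r$, the $r$-jet of $F(\ee)$ lies in $L^r(K)$.
\end{proposition}
\begin{proof}
The operator $C_t$ of each summand is invertible on that summand and zero on the others. So the Higgs algebra of $\ee$, which is the tangent algebra of $F(\ee)$, is the product of those of the summands. We use induction on the sum of the indices, for all fields $K$ at once. If this sum is zero, each factor is generated by one element. Then so is the product, and Proposition~\ref{prop:L} applies.

Suppose that a summand $\ee_1$, with fibre $E$, has index $q\geq1$. The radical of $\eta$ on $Z$ is $K\sigma$. By (c) there are $s$-horizontal sections $n_j$ whose values are orthonormal and give a basis of $Z/K\sigma$. The endomorphism
\[
\Pi=\sum_jP(\,\cdot\,,n_j)\,n_j
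\]
is self-adjoint and commutes with all the $D_{s_i}$. Replacing $D_t$ by $D_t+\eps\Pi$, we therefore obtain a $(TP)$-structure over $R=K[\eps]_{(\eps)}$. We keep the other summands and the marking. The vector $e$ remains cyclic by Nakayama's lemma.

This gives a formal germ over $R$ which specialises to $F(\ee)$. An equation of $L^r$, evaluated on its jet, is an element of $R$. It suffices to show that this element vanishes in the algebraic closure $K'$ of $K(\eps)$. We work over $K'$ from now on. The deformed summand is still adapted, and we shall restrict it to a hypersurface so as to lower its index.

Write $X_i=C_{s_i}$, and let $Y$ be the deformed $C_t$. We have $X_iX_j=\delta_{ij}\,\sigma\otimes\sigma$ and $Z=\bigcap\ker X_i$. Since $Y$ commutes with the $X_i$, it preserves $Z$ and $Y\sigma=\gamma\sigma$ for some $\gamma$. We have $\gamma\in K$, because the term in $\eps$ kills $\sigma$. The same commutation gives
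\[
(Y-\gamma)E\subset\sigma^\perp,\qquad (Y-\gamma)\sigma^\perp\subset Z .
\]
On $Z/K'\sigma$, the operator $Y$ is the sum of $\eps$ and an operator defined over $K$, so $\gamma$ is not an eigenvalue there. It follows that the generalised $\gamma$-eigenspace of $Y$ has dimension $q+2$, and that the other generalised eigenspaces lie in $Z$.

The Higgs algebra $K'[X_1,\dots,X_q,Y]$ has a cyclic vector. It splits accordingly as $A'\times A''$, where $\dim A'=q+2$, the $X_i$ lie in $A'$, and $Y$ generates $A''$. The elements $1,X_1,\dots,X_q,\sigma\otimes\sigma$ form a basis of $A'$, so the component of $Y$ in $A'$ is
\[
\gamma+\sum c_iX_i+c_0\,\sigma\otimes\sigma .
\]
Choose $\lambda\neq-c_q$. The operator $Y+\lambda X_q$ has the same eigenvalues as $Y$ on each factor. So the algebra generated by $Y+\lambda X_q$ and $X_1,\dots,X_{q-1}$ contains $A''$ and the element $(c_q+\lambda)X_q+c_0\,\sigma\otimes\sigma$. The square of this element is a non-zero multiple of $\sigma\otimes\sigma$. Hence these operators generate the whole Higgs algebra.

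Let $\kappa$ and $w$ be given by Lemma~\ref{lem:kappa} for the vector $x_q$. As $X_ix_q=\delta_{iq}\sigma$, we have $dw=ds_q$ at the origin. The hypersurface $w=\lambda t$ has coordinates $(t,s_1,\dots,s_{q-1})$, and the corresponding operators on $E$ are $Y+\lambda X_q,X_1,\dots,X_{q-1}$. Along its $s$-directions $t$ and $w$ are constant, so $\kappa$ becomes $s$-horizontal. Condition (c) thus holds for $Z\oplus K'x_q$, and the restriction is adapted of index $q-1$. The Higgs algebra has not changed, so neither has the Frobenius germ. We conclude by induction.
\end{proof}

\begin{theorem}
\label{thm:generic}
Let $M$ be a Frobenius manifold such that $\rho(T_tM)\leq1$ for all $t$ in a non-empty open set. Then every germ of $M$ is a limit of massive Frobenius germs.
\end{theorem}
\begin{proof}
By Corollary~\ref{cor:point} it is enough to treat one germ. Choose a point of the given open set near which the number of local factors and the dimension of the square of the radical are constant. Apply Lemma~\ref{lem:split} at this point.

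The factors $M_j$ of embedding dimension $k\geq2$ satisfy \eqref{eq:hyp}, and we restrict them as in Proposition~\ref{prop:slice}. A factor with $k\leq1$ is restricted to a curve tangent to an invertible generator of its tangent algebra; this is adapted of index $0$. On the product of these submanifolds, $\ee(M)$ is an external sum of adapted structures with unchanged Higgs algebra. We give it the natural marking of $\ee(M)$ and apply Proposition~\ref{prop:deform}.
\end{proof}

\begin{theorem}
\label{thm:main}
For a Frobenius algebra $A$ the following are equivalent:
\begin{enumerate}
\item every Frobenius germ with tangent algebra $A$ is a limit of massive ones;
\item $\iota(A)\leq1$;
\item each local factor of $A$ is the Jacobian algebra of a singularity $A_\mu$ or $D_\mu$, or the algebra $Q_3$.
\end{enumerate}
\end{theorem}
\begin{proof}
The last two conditions are equivalent by Lemma~\ref{lem:iota}. The first implies the second by Proposition~\ref{prop:many}. The converse follows from Corollary~\ref{cor:semi} and Theorem~\ref{thm:generic}.
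\end{proof}

\begin{corollary}
\label{cor:five}
Every Frobenius germ of dimension $n$ is a limit of massive ones if and only if $n\leq5$.
\end{corollary}
\begin{proof}
If $n\leq5$, then $\iota\leq1$ by Lemma~\ref{lem:iota}. If $n\geq6$, then $\iota(Q_{n-2})=\lfloor n/2\rfloor-1\geq2$.
\end{proof}

Thus a polynomial differential identity which holds for all massive solutions of the WDVV equations holds for all solutions when $n\leq5$. For each $n\geq6$ some such identity fails.

\begin{corollary}
\label{cor:ci}
Let $X$ be a smooth complete intersection of dimension $d\geq3$ in a projective space, with $K_X$ nef. Then its even quantum cohomology, primitive classes included, is a limit of massive Frobenius manifolds.
\end{corollary}
\begin{proof}
Consider a non-zero genus zero invariant of non-zero degree. Its insertions have complex degrees $d_i\geq1$ with $\sum(d_i-1)\leq d-3$. So at most one insertion is primitive. Exactly one is impossible, since the primitive cohomology has no monodromy invariants. Hence the primitive classes enter only in the cubic part of the potential. The rest converges near the large radius limit (\cite{Iri07}).

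By the same inequality, the classes of positive degree form a nilpotent ideal $\mx$. Near the large radius limit it is generated by the hyperplane class and the primitive classes. The latter annihilate $\mx^2$, so $\rho\leq1$.
\end{proof}

\begin{remark}
\label{rem:euler}
The first germs which are not limits have an Euler field. Take
\[
F=\tfrac12t_0^2t_5+t_0(t_1t_3+t_2t_4)+t_1^2t_2+\Phi(t_1,t_2),
\]
which is of the form \eqref{eq:many}, with Euler field $t_0\partial_0-t_3\partial_3-t_4\partial_4-2t_5\partial_5$. Its tangent algebra is the Jacobian algebra of $E_6$.

On the other hand, Corollary~\ref{cor:five} fails if the approximating germs must have Euler fields. Massive germs with Euler field are solutions of a rational system of ordinary differential equations (\cite[Lecture~3]{Dub96}). Their $r$-jets therefore lie in a variety whose dimension is bounded independently of $r$. They cannot approximate all the four-dimensional potentials $\frac12t_0^2t_3+t_0t_1t_2+\Phi(t_1)$.
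\end{remark}

\section{The number of solutions}
\label{sec:growth}

Let $W^r(A)\subset J^r$ be the Zariski closure of the set of $r$-jets of germs with tangent algebra isomorphic to $A$. Let $W^r_n$ be that of the $r$-jets of all germs of dimension $n$. As usual in the theory of overdetermined systems, we say that a class of solutions depends on functions of $\delta$ variables if the dimension of its $r$-jets lies between two positive multiples of $r^\delta$ for large $r$.

The Frobenius algebra structures $(\eta,e,c)$ on $V$ form a variety. We partition it into finitely many smooth locally closed strata, on each of which the rank of the trace form and the dimension of the square of the radical are constant. Locally along a stratum the algebra is a product of bundles $\oo\oplus\mx_j$ of local algebras, and each $\mx_j^2$ is a subbundle. For a point $y$ of a stratum $\mathcal Y$, with algebra $A_y$, put
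\[
\mathfrak g_y=\{\varphi\in\Sym^3V^*:(0,0,\varphi)\in T_y\mathcal Y\},\qquad \Xi_y=\{p\in V^*:p^3\in\mathfrak g_y\}.
\]

\begin{lemma}
\label{lem:char}
We have $\dim\Xi_y\leq\max(1,\rho(A_y))$.
\end{lemma}
\begin{proof}
Clearly $\Xi_y\subset\Xi(A_y)$. By Lemmas~\ref{lem:iota} and~\ref{lem:xi}, it is enough to show the following: if $p\in\Xi_y$ is a derivation at a local factor $A$ with $k\geq2$, then $p$ vanishes on $\nx$. Write $p=\eta(\pi,\cdot)$ with $\pi\in\nx$. We must show that $\pi\in\mx^2$.

We work modulo $\eps^2$ with the product $a\circ b+\eps p(a)p(b)\pi$. The decomposition into factors is unchanged. The deformed maximal ideal of $A$ is the kernel of the trace. It is spanned by the elements $a-\eps\nu p(a)e$, where $a\in\mx$ and $\nu=p(\pi)/\dim A$. Its square is a subbundle, since $p^3$ is tangent to the stratum. Multiplying two such elements, we obtain
\begin{equation}
\label{eq:rank}
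p(a)p(b)\pi-\nu p(a)b-\nu p(b)a\in\mx^2\qquad\text{whenever }a,b\in\mx\text{ and }a\circ b=0 .
\end{equation}
As $k\geq2$, there is $b\in\mx\setminus\mx^2$ with $p(b)=0$. By \eqref{eq:N}, $\pi\circ b=0$. So \eqref{eq:rank} gives $\nu p(\pi)=0$, that is, $\nu=p(\pi)=0$.

Suppose that $\pi\notin\mx^2$, and choose $\xi\in\nx$ with $p(\xi)\neq0$. Since $p$ kills $\pi$ and $\sigma$, the vectors $\xi$ and $\pi$ are independent modulo $\sigma$. Hence there is $b\in\mx$ with $\eta(\xi,b)=0$ and $p(b)\neq0$. Then $\xi\circ b=0$, and \eqref{eq:rank} gives $\pi\in\mx^2$, a contradiction.
\end{proof}

\begin{theorem}
\label{thm:growth}
For every Frobenius algebra $A$ we have $\dim W^r(A)=O(r^{\max(1,\iota(A))})$. If $\iota(A)\geq2$, the germs with tangent algebra $A$ depend on functions of $\iota(A)$ variables. For $n\geq6$, the solutions of the WDVV equations in dimension $n$ depend on functions of $\lfloor n/2\rfloor-1$ variables.
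\end{theorem}
\begin{proof}
The lower bounds are given by Proposition~\ref{prop:many}, applied to $A$ and to $Q_{n-2}$.

For the upper bounds, fix $\delta\geq1$ and a stratum $\mathcal Y$. Let $\mathfrak g_y^{(j)}$ be the space of forms of degree $j$ whose derivatives of order $j-3$ all lie in $\mathfrak g_y$. It is dual to the part of degree $j$ of $\Sym V/(\mathfrak g_y^\perp)$, and the zero set of the ideal $(\mathfrak g_y^\perp)$ is $\Xi_y$. By generic flatness and Noetherian induction, the ideals generated by cubics in $n$ variables have only finitely many Hilbert functions. So there is a constant $C$ such that
\[
\dim\mathfrak g_y^{(j)}\leq Cj^{\delta-1}\qquad\text{whenever }\dim\Xi_y\leq\delta .
\]

Let $\mathcal Y^r\subset J^r$ be the constructible set of jets with the following two properties. The $3$-jet is a point $y\in\mathcal Y$ with $\dim\Xi_y\leq\delta$, and the map $t\mapsto(\eta,e,F'''(t))$ satisfies the local equations of $\mathcal Y$ up to order $r-3$. If two points of $\mathcal Y^j$ have the same $(j-1)$-jet, their terms of degree $j$ differ by an element of $\mathfrak g_y^{(j)}$. Therefore $\dim\mathcal Y^r=O(r^\delta)$.

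Take a germ with tangent algebra $A$, and put $\delta=\max(1,\iota(A))$. There is a dense set of points near each of which $(\eta,e,F'''(t))$ stays in one stratum. By Corollary~\ref{cor:semi} and Lemma~\ref{lem:char}, the $r$-jets at such points close to the origin lie in one of the sets $\mathcal Y^r$. Hence $W^r(A)$ is contained in the union of their closures. For $n\geq6$, Lemma~\ref{lem:iota} allows us to take $\delta=\lfloor n/2\rfloor-1$ for all $A$ at once, which bounds $W_n^r$.
\end{proof}

\section{An example: threefolds with $b_2=3$}
\label{sec:example}

The potentials \eqref{eq:many} are artificial. We show finally that the same phenomenon occurs in quantum cohomology. The threefolds are small resolutions of nodal hypersurfaces, in which we can prescribe the classes of the exceptional curves.

\begin{lemma}
\label{lem:threefold}
Let $(a_1,b_1),\dots,(a_m,b_m)$ be pairs of positive integers. There is a smooth projective threefold $X$ with $b_2(X)=3$ and $K_X$ nef and big, and there are divisors $S_1,S_2$ on $X$, with the following properties. The irreducible curves $C$ with $K_X\cdot C=0$ are finitely many disjoint smooth rational curves with normal bundle $\oo(-1)^2$. For $m$ of them the pairs $(S_1\cdot C,S_2\cdot C)$ are the given ones. For the others they belong to
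\begin{equation}
\label{eq:five}
\{(1,0),(0,1),(2,0),(1,1),(0,2)\}.
\end{equation}
\end{lemma}
\begin{proof}
Choose distinct points $P_1,\dots,P_m\in\cc^4\subset\pp^4$. At $P_i$ take a quadric cone of rank four with vertex $P_i$, and $\ell_i=a_i+b_i$ planes of the same ruling. These planes are pairwise transversal.

Let $\Sigma_1$ and $\Sigma_2$ be two copies of $\pp^2$. For each $i$, mark $a_i$ points on $\Sigma_1$ and $b_i$ points on $\Sigma_2$. Consider the maps $\Sigma_1\sqcup\Sigma_2\to\pp^4$ given by forms of large degree which agree at the marked points, up to order $\max\ell_i$, with linear parametrisations of the chosen planes. The $1$-jets of these forms at any three unmarked points can be chosen freely. A dimension count shows that a general such map is an immersion, that only the marked points map to the $P_i$, and that its other multiple points are finitely many transversal double points. Let $Z=Z_1\cup Z_2$ be its image.

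At each singular point of $Z$, the ideal of $Z$ lies in the square of the maximal ideal $\mx$. We claim that it contains an element with non-degenerate quadratic part. This is clear at a transversal double point. At $P_i$, let $I_1,\dots,I_{\ell_i}$ be the ideals of the branches. The equation of the cone vanishes to order $>\ell_i$ on each branch. Since $I_j+I_l=\mx$ for $j\neq l$, its restriction to the $j$-th branch is that of an element of $\mx^2\prod_{l\neq j}I_l\subset\mx^3$. Subtracting these elements proves the claim.

Let $\overline X$ be a very general hypersurface of large degree $d$ containing $Z$. It is smooth outside $Z$ and has nodes at the singular points of $Z$. On the smooth part of $Z$, its singular points are the zeros of a general section of the twisted conormal bundle. These zeros are simple and finite in number, so they are nodes too.

We use the theorem of J.~Brevik and S.~Nollet (\cite[Theorem~1.7]{BreNol11}). It says that if a subscheme of codimension two in $\pp^4$ lies on a normal hypersurface, then the class group of a general hypersurface of large degree containing it is freely generated by the hyperplane class and the components of codimension two. Thus $\operatorname{Cl}\overline X\cong\zz^3$.

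A smooth surface through a node generates the local analytic class group $\zz$, with a sign given by the ruling of its tangent plane. The branches of $Z$ through a node are transversal, so they all have the same sign. At each node choose the small resolution on which their strict transforms have degree $+1$ on the exceptional curve. Let $X$ be the resulting manifold and $S_j$ the strict transform of $Z_j$. Then $S_j\cdot C$ is the number of branches of $Z_j$ at the node below $C$, as required.

The divisor $S_1+S_2$ is ample over $\overline X$, so $X$ is projective. The canonical bundle of $X$ is the pull-back of $\oo(d-5)$. Finally, $H^1(\oo_X)=H^2(\oo_X)=0$ because nodes are rational singularities, so $H^2(X,\zz)=\operatorname{Pic}X=\operatorname{Cl}\overline X$.
\end{proof}

As $K_X$ is nef, the only genus zero invariants of non-zero degree with even insertions are those with divisor insertions and degree orthogonal to $K_X$. By the multiple cover formula (\cite{AspMor93,Voi96}), the potential of the even quantum cohomology is
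\begin{equation}
\label{eq:pot}
F_X(t)=\frac16\int_Xt^3+\sum_C\Li_3\big(\exp(t\cdot C)\big).
\end{equation}
The sum runs over the exceptional curves, and $t\cdot C$ is the integral over $C$ of the component of $t$ in $H^2$. This defines a Frobenius manifold of dimension $8$ on the domain where all the $t\cdot C$ have negative real part.

\begin{theorem}
\label{thm:example}
There is a smooth projective threefold with $b_2=3$ such that no germ of its even quantum cohomology is a limit of massive Frobenius germs, although all the tangent algebras are smoothable.
\end{theorem}
\begin{proof}
Frobenius algebras of dimension $8$ are smoothable by \cite{CJN15}.

Let $\mathcal P_r$ be the space of polynomials in $\tau_1,\tau_2$ with terms of degrees $4,\dots,r$. Pull back the points of $L^r$, for $n=8$, by all linear maps $\cc^2\to V$, and discard the cubic terms. By Proposition~\ref{prop:L}, this gives a constructible set $\mathcal Z_r\subset\mathcal P_r$ of dimension $O(r)$.

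Let $\chi(a,b)$ and $\psi(a,b)$ be the images in $\mathcal P_r$ of the Taylor series at the origin of $f=\exp(a(\tau_1-1)+b(\tau_2-1))$ and of $\Li_3(f)$. A polynomial vanishing at all pairs of positive integers is zero, so the $\chi(a,b)$ with $a,b\geq1$ span $\mathcal P_r$. We have $\psi(a,b)=\sum_{l\geq1}l^{-3}\chi(la,lb)$. M\"obius inversion, which converges absolutely, shows that the $\psi(a,b)$ with $a,b\geq1$ span $\mathcal P_r$ too. Their finite sums are therefore Zariski dense.

Let $U\subset\mathcal P_r$ be spanned by the five vectors $\psi(a,b)$ with $(a,b)$ in \eqref{eq:five}. The dimension of $\mathcal P_r$ grows quadratically, so $\mathcal Z_r+U$ is not dense for large $r$. Choose pairs of positive integers with
\[
\sum_i\psi(a_i,b_i)\notin\mathcal Z_r+U,
\]
and let $X$ be given by Lemma~\ref{lem:threefold}. By \eqref{eq:pot}, the image in $\mathcal P_r$ of $F_X\big((\tau_1-1)S_1+(\tau_2-1)S_2\big)$ is congruent to this sum modulo $U$. It does not lie in $\mathcal Z_r$, so the germ at $-S_1-S_2$ is not a limit. By Corollary~\ref{cor:point}, no germ is.
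\end{proof}

In particular, this Frobenius manifold cannot be obtained as in \cite{deGre}, by letting the Frobenius structures on unfoldings of isolated critical points converge on a singular fibre.

\end{document}
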